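\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Ai}{\operatorname{Ai}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Validity of the triple deck]{Validity of the triple-deck approximation for steady Navier--Stokes flow over a hump}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the steady triple-deck equations from the two-dimensional Navier--Stokes equations with the no-slip condition. A hump of length $\varepsilon^{3/8}$ and height $h\varepsilon^{5/8}$ is placed under the Blasius boundary layer, where $h$ is small but independent of the viscosity $\varepsilon$. In a box of fixed size we construct exact steady solutions that are $O(\varepsilon^{1/8})$-close to the Blasius flow. We prove that in each of the three decks they converge to the solution of the nonlinear triple-deck system, including its nonlocal pressure--displacement law. The proof uses no matched expansion. It rests on a weighted estimate for the Rayleigh vorticity, written in streamline coordinates, that is uniform in the viscosity at every streamwise frequency.
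\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{The problem setup}

We consider the steady incompressible Navier--Stokes equations
\begin{equation}\label{NS}
\left\{\begin{aligned}
u^\varepsilon u^\varepsilon_x+v^\varepsilon u^\varepsilon_y+P^\varepsilon_x&=\varepsilon(u^\varepsilon_{xx}+u^\varepsilon_{yy}),\\
u^\varepsilon v^\varepsilon_x+v^\varepsilon v^\varepsilon_y+P^\varepsilon_y&=\varepsilon(v^\varepsilon_{xx}+v^\varepsilon_{yy}),\\
u^\varepsilon_x+v^\varepsilon_y&=0.
\end{aligned}\right.
\end{equation}
Let $f$ be the Blasius function,
\[
f'''+\tfrac12ff''=0,\qquad f(0)=f'(0)=0,\qquad f'(\infty)=1,\qquad \gamma:=f''(0).
\]
It is classical \cite{Weyl} that $f''>0$ and $f'''\le0$ on $[0,\infty)$, and that for some $b>0$ the function $f(\eta)-\eta+b$ decays faster than any power, together with all its derivatives. The Blasius velocity on a plate with leading edge at $x=-1$ is
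\[
u_B(x,y)=f'\big(y/\sqrt{\varepsilon(1+x)}\big).
\]
Since $f$ is analytic at $0$, this also makes sense slightly below $y=0$.

Put $\theta:=\varepsilon^{1/8}$. Given $F\in C_c^\infty(\bR)$, we deform the plate near $x=0$, work in
\[
\Omega_\varepsilon:=\{|x|<L,\ \theta^5F(x/\theta^3)<y<H\},
\]
and impose the no-slip condition
\begin{equation}\label{noslip}
u^\varepsilon=v^\varepsilon=0\qquad\text{on }y=\theta^5F(x/\theta^3).
\end{equation}

Triple-deck theory predicts that the flow at $x=\theta^3X$ splits into three layers. These are the \emph{lower deck} $y=\theta^5Y$, the \emph{main deck} $y=\theta^4\eta$ and the \emph{upper deck} $y=\theta^3Z$. All three should be governed by the system
\begin{equation}\label{TD}
\left\{\begin{aligned}
&uu_X+vu_Y+P'(X)=u_{YY},\qquad u_X+v_Y=0&&\text{for }Y>F(X),\\
&u=v=0&&\text{on }Y=F(X),\\
&u-\gamma Y\to\gamma A(X)&&\text{as }Y\to\infty,\\
&P=|\partial_X|A=\frac1\pi\,\mathrm{p.v.}\!\int_\bR\frac{A'(X')}{X-X'}\,dX',\qquad A(\pm\infty)=0.
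\end{aligned}\right.
\end{equation}
In contrast with Prandtl's equations, the pressure is an unknown, and it depends nonlocally on the displacement $A$. The aim of this paper is to prove this prediction.

\subsection{Main results}

\begin{theorem}[Existence of steady state]\label{Thm_exist}
There are absolute constants $L,H,h_0,C>0$ with the following property. Let $F\in C_c^\infty(\bR)$ satisfy $\|F\|_{H^3}\le h_0$. Then, for all sufficiently small $\varepsilon$, the problem \eqref{NS}--\eqref{noslip} has a solution in $\Omega_\varepsilon$ that is smooth up to the wall and satisfies
\begin{equation}\label{close}
|u^\varepsilon-u_B|+|v^\varepsilon|\le C\varepsilon^{1/8}\qquad\text{in }\Omega_\varepsilon.
\end{equation}
\end{theorem}

\begin{theorem}[Triple-deck limit]\label{Thm_limit}
For $F$ as above, \eqref{TD} has exactly one solution $(u,v,P,A)$ in the class \eqref{class}. As $\varepsilon\to0$, the solutions constructed for Theorem \ref{Thm_exist} behave as follows.
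\begin{enumerate}
\item[(i)] \emph{Lower deck.} At $(x,y)=(\theta^3X,\theta^5Y)$, locally uniformly in $\{Y\ge F(X)\}$,
\[
\theta^{-1}u^\varepsilon\to u,\qquad \theta^{-3}v^\varepsilon\to v,\qquad \theta^4(u^\varepsilon_y-v^\varepsilon_x)\to u_Y.
\]
Moreover, $\theta P^\varepsilon_x\to P'$ in distributions.
\item[(ii)] \emph{Main deck.} At $(x,y)=(\theta^3X,\theta^4\eta)$, locally uniformly in $\{\eta>0\}$,
\[
\theta^{-2}v^\varepsilon\to-A'(X)f'(\eta).
\]
\item[(iii)] \emph{Upper deck.} At $(x,y)=(\theta^3X,\theta^3Z)$, locally uniformly in $\{Z>0\}$,
\[
\theta^{-2}v^\varepsilon\to-\big(e^{-Z|\partial_X|}A'\big)(X).
\]
\end{enumerate}
If $F\not\equiv0$, the limiting wall shear $u_Y(X,F(X))$ is not identically $\gamma$.
\end{theorem}

Some comments are in order.
\begin{itemize}
\item The bound $h_0$ does not depend on $\varepsilon$. The nonlinear terms and the viscous--inviscid interaction therefore both survive in the limit, and the hump changes the skin friction at leading order. There is no body force, no wall slip and no analyticity assumption.
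\item The constants $h_0$, $L$ and $H$ are small, and the flows we obtain are attached. Humps high enough to cause separation are not covered.
\item We do not prescribe the velocity on the three artificial sides of $\Omega_\varepsilon$. It comes out of the construction and satisfies \eqref{close}. The limit does not depend on how these sides are treated, since Section \ref{sec:limit} uses only the equations in the box and the uniform bound \eqref{ball}.
\item The new statement is the passage from \eqref{NS} to \eqref{TD}. We do not claim priority for the solvability of \eqref{TD} with small data.
\end{itemize}

\subsection{Background and motivations}

Prandtl's theory computes the pressure from the outer flow first and the boundary layer afterwards. This order cannot describe upstream influence, and it leads to a singularity at separation; see \cite{DM} for a proof of the latter. Building on Lighthill's linear analysis \cite{Lighthill}, Stewartson \cite{Stewartson}, Neiland \cite{Neiland} and Messiter \cite{Messiter} introduced the triple deck, in which both are found together. It became the standard asymptotic model for trailing edges, corners, roughness and separation. The hump problem \eqref{TD} goes back to Smith \cite{Smith}; see also \cite{SBJH}. These derivations are formal.

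Rigorous work has concentrated on the model itself. The unsteady system is well posed for analytic data \cite{IV}, and in a Gevrey class for concave data \cite{GIM}, and it is ill posed in general \cite{DG}. For the steady system, Iyer and Maekawa \cite{IMae} proved local rigidity of the Couette flow. We also recall a 2025 preprint of M.~Dong, C.~Wang and collaborators on steady solutions over small roughness, for which we cannot give a precise reference.

On the Navier--Stokes side, steady Prandtl expansions with no slip were justified by Guo and Iyer \cite{GI}, by Gao and Zhang \cite{GZ1,GZ2}, and globally in $x$ by Iyer and Masmoudi \cite{IM}. Recent extensions treat axisymmetric flows \cite{GLMZ} and strong suction \cite{MWWWW}. In all of these the leading pressure is that of a given Euler flow. G\'erard-Varet and Maekawa \cite{GM} and Chen, Wu and Zhang \cite{CWZ} estimated the steady Orr--Sommerfeld operator at all frequencies and deduced stability of forced shear layers. To the best of our knowledge, the nonlinear triple deck has not previously been obtained as a limit of Navier--Stokes solutions.

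Our method is adapted from Guo and Yang \cite{GY}, who study the dynamic stability of channel flows with inflow and a small wall slip. We take three things from their paper.
\begin{enumerate}
\item[(a)] The unknowns: the \emph{Rayleigh vorticity} $U\Delta\phi-U''\phi$ and the quotient $\phi/U$, where $\phi$ is the perturbed stream function.
\item[(b)] A vorticity estimate with a weight that decreases downstream. On a short domain it makes transport dominate the curvature of the profile.
\item[(c)] A weighted Hardy inequality, which repairs the degeneracy of $U$ at the wall.
\end{enumerate}
In \cite{GY} the wall vorticity is controlled by the slip condition. Here it is controlled by a positive boundary term in the quotient estimate, a term that appears in \cite{GI,GZ1,GZ2}. The streamline coordinates are those of von Mises and of Dubreil-Jacotin \cite{DJ}.

\subsection{Notations}

The normal variable will be $s\in[0,S]$, where $S:=2H\theta^{-5}$. We write $\|\cdot\|_r$ for the $L^r$ norm in $s$, and
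\[
w:=(1+\theta s)^2,\qquad \|g\|_w:=\|\sqrt w\,g\|_2,\qquad \nabla:=(\theta^2\partial_X,\partial_s),\qquad \Delta:=\nabla\cdot\nabla .
\]
Note that $\|g\|_1\le\theta^{-1/2}\|g\|_w$. We set $\langle k\rangle=(1+k^2)^{1/2}$. Throughout, $H\le L$ are small, and $\theta$ is small in terms of $L$, $H$ and $F$. Constants in $\lesssim$ and $O(\cdot)$ are absolute unless a dependence is indicated. In Section \ref{sec:limit} they may also depend on test functions and on compact sets.

\subsection{Overview of the proof}

The hump displaces the whole boundary layer by the thickness of the lower deck. In Eulerian variables this produces large terms that cancel. We therefore take the vertical displacement $q$ of the streamlines as the unknown. It is a nonlinear version of the quotient. The hump becomes a Dirichlet condition for $q$, and every nonlinear coefficient depends only on $\nabla q$.

The linear part consists of a transport--diffusion equation for the vorticity $\zeta$ and the degenerate elliptic equation $-\nabla\cdot(U^2\nabla q)=U\zeta$. We solve it with the weight $e^{-x/L}$ and obtain an estimate that loses neither derivatives nor powers of $\varepsilon$. A contraction argument then gives Theorem \ref{Thm_exist}. This is done in Section \ref{sec:estimates}.

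In Section \ref{sec:limit} the three decks are recovered by compactness. The law $P=|\partial_X|A$ follows by tracking one flux from the wall to the upper deck. The description of the Blasius flow in streamline coordinates is postponed to Section \ref{sec:approx}.

\section{Uniform estimates on the short plate}\label{sec:estimates}

\subsection{The setup}

Let $\psi$ be the stream function, so that $(u^\varepsilon,v^\varepsilon)=(\psi_y,-\psi_x)$. With $x=\theta^3X$, $y=\theta^5Y$ and $\psi=\theta^6\Psi$, the equations \eqref{NS} become
\begin{equation}\label{scaled}
\omega=\Psi_{YY}+\theta^4\Psi_{XX},\qquad \Psi_Y\omega_X-\Psi_X\omega_Y=\omega_{YY}+\theta^4\omega_{XX}.
\end{equation}
We look for streamlines that are graphs:
\[
\Psi\big(X,s+\mathsf q(X,s)\big)=\theta^{-2}f(\theta s),\qquad 0\le s\le S.
\]
Set $U(s):=\theta^{-1}f'(\theta s)$. This function is increasing and concave, and
\[
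U(0)=0,\qquad U'(0)=\gamma,\qquad \min(s,\theta^{-1})\lesssim U\lesssim\min(s,\theta^{-1}).
\]
With $\mathsf p=(\mathsf p_1,\mathsf p_2):=\nabla\mathsf q$, the velocity is
\begin{equation}\label{velocity}
u^\varepsilon=\frac{\theta U}{1+\mathsf p_2},\qquad v^\varepsilon=\mathsf p_1u^\varepsilon .
\end{equation}
Thus \eqref{noslip} holds if $\mathsf p$ is small and $\mathsf q(X,0)=F(X)$. Define
\[
M(\mathsf p):=\begin{pmatrix}1+\mathsf p_2&-\mathsf p_1\\-\mathsf p_1&\dfrac{1+\mathsf p_1^2}{1+\mathsf p_2}\end{pmatrix},\qquad
E(\mathsf p):=\Big(-\frac{\mathsf p_1}{1+\mathsf p_2},\ \frac{1+\mathsf p_1^2}{2(1+\mathsf p_2)^2}\Big).
\]
Then $M(0)=I$ and $DE(0)=-I$. In the variables $(X,s)$, the operator $\partial_Y^2+\theta^4\partial_X^2$ is $(1+\mathsf p_2)^{-1}\nabla\cdot(M\nabla\,\cdot\,)$. Apply this to $\Psi$, multiply by $U$ and use $\partial_s\mathsf p_1=\theta^2\partial_X\mathsf p_2$. Then apply it to $\omega$. We find that \eqref{scaled} is equivalent to
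\begin{equation}\label{system}
U\omega=\nabla\cdot\big(U^2E(\mathsf p)\big),\qquad U\omega_X=\nabla\cdot\big(M(\mathsf p)\nabla\omega\big).
\end{equation}

The following approximate solution is constructed in Section \ref{sec:approx}. Below $x=\theta^3X$ and $\sigma=\theta s$, and $\partial_x$ is taken at fixed $s$.

\begin{proposition}\label{prop:approx}
For $|x|\le\frac12$ and $0\le s\le S$ there are smooth functions $q^0,\omega^0,N^0,G^0$ such that $q^0(X,0)=0$, $\omega^0(0,0)=\gamma$ and, with $p^0=\nabla q^0$,
\[
\nabla\cdot(U^2E(p^0))-U\omega^0=\nabla\cdot(U^2N^0),\qquad \nabla\cdot(M(p^0)\nabla\omega^0)-U\omega^0_X=\nabla\cdot G^0 .
\]
For $0\le j\le6$ they satisfy
\begin{gather*}
|q^0|\lesssim\theta^{-1}\big(|x|+(\theta^5s)^2\big),\qquad |p^0_2|\lesssim|x|+\theta^4,\qquad |\partial_x^jp^0_1|\lesssim\theta^4,\qquad |\partial_x^jp_2^0|+|\partial_x\omega^0|\lesssim1,\\
|\partial_x^j\nabla\omega^0|\lesssim\frac{\theta}{(1+\sigma)^2},\qquad |\partial_x^jN^0|\lesssim\frac{\theta^4}{(1+\sigma)^2}+\theta^8,\qquad |\partial_x^jG^0|\lesssim\frac{\theta^5}{(1+\sigma)^2},\\
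\Big|\frac{\theta U}{1+p_2^0}-u_B\big(x,\theta^5(s+q^0)\big)\Big|\lesssim\theta^4 .
\end{gather*}
\end{proposition}

Write $\mathsf q=q^0+q$, $\omega=\omega^0+\zeta$ and $p=\nabla q$. Then \eqref{system} reads
\begin{equation}\label{linear}
\left\{\begin{aligned}
&U\zeta=\nabla\cdot\big(U^2(N-\nabla q)\big),\qquad U\zeta_X-\Delta\zeta=\nabla\cdot G,\\
&q|_{s=0}=F,\qquad q|_{s=S}=\zeta|_{s=S}=0,
\end{aligned}\right.
\end{equation}
where the conditions at $s=S$ are our choice, and
\begin{equation}\label{NG}
\begin{aligned}
N&=E(p^0+p)-E(p^0)+p+N^0,\\
G&=\big(M(p^0+p)-I\big)\nabla\zeta+\big(M(p^0+p)-M(p^0)\big)\nabla\omega^0+G^0 .
\end{aligned}
\end{equation}
If $N=0$ and $\phi=-Uq$, then $U\zeta=U\Delta\phi-U''\phi$. This is the Rayleigh vorticity of \cite{GY}.

We solve \eqref{linear} for $X\in\bR$ with the weight
\[
W:=e^{-x/L}=e^{-\lambda X},\qquad \lambda:=\theta^3/L .
\]
Let $\hat g(k,s)$ be the Fourier transform in $X$ of $Wg$. Then $\partial_X$ acts as multiplication by $\kappa$, where
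\[
\kappa:=\lambda+ik,\qquad \beta:=\theta^2|\kappa|,\qquad \mu:=|\kappa|^{1/3}+\beta .
\]
The length $1/\mu$ is the thickness of the viscous sublayer at frequency $k$. The weight gives
\begin{equation}\label{short}
\theta\le L^{1/3}|\kappa|^{1/3}\le L^{1/3}\mu .
\end{equation}
For functions of $s$ we set
\[
\cD(\zeta)^2:=\|\zeta'\|_w^2+\beta^2\|\zeta\|_w^2+|\kappa|\,\|\sqrt U\zeta\|_w^2,\qquad |p|_k:=\|p\|_\infty+\mu\|p\|_1 .
\]
The function spaces are defined by the norms
\[
\|p\|_\bP^2:=\int\langle k\rangle^4|\hat p|_k^2\,dk,\quad
\|G\|_\bG^2:=\int\langle k\rangle^4\mu^{-1}\|\hat G\|_w^2\,dk,\quad
\|\zeta\|_\bZ^2:=\int\langle k\rangle^4\mu^{-1}\cD(\hat\zeta)^2\,dk .
\]
Elements of $\bP$ are taken to be continuous in $s$. Clearly $\|\nabla\zeta\|_\bG\lesssim\|\zeta\|_\bZ$.

\subsection{Preliminary estimates}

Here and in the next subsection $k$ is fixed and primes denote $s$-derivatives. We abbreviate $\|\nabla q\|_r:=\|q'\|_r+\beta\|q\|_r$.

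\begin{lemma}[Weighted Hardy inequality]\label{lem:hardy}
If $\zeta\in H^1(0,S)$ and $\zeta(S)=0$, then
\[
\mu\|\zeta\|_w+\mu^{1/2}\|\zeta\|_\infty\lesssim\cD(\zeta).
\]
\end{lemma}

\begin{proof}
Let $d=|\kappa|^{-1/3}$. By \eqref{short}, $2d\le\theta^{-1}$. Hence $U\gtrsim d$ for $s\ge d$, and $w\le4$ for $s\le2d$. Also
\[
\int_0^d|\zeta|^2\lesssim d^2\int_0^{2d}|\zeta'|^2+\int_d^{2d}|\zeta|^2 .
\]
These facts give $d^{-1}\|\zeta\|_w\lesssim\cD(\zeta)$. To finish, use $\beta\|\zeta\|_w\le\cD(\zeta)$ and $\|\zeta\|_\infty^2\le2\|\zeta\|_2\|\zeta'\|_2$.
\end{proof}

\begin{lemma}\label{lem:elliptic}
For $N\in L^1(0,S)$, the problem
\begin{equation}\label{ell}
\big(U^2(q'-N_2)\big)'=\beta^2U^2q+\beta U^2N_1,\qquad q(S)=0,
\end{equation}
has a unique solution with $q'\in L^1$. It satisfies $\|\nabla q\|_r\lesssim\|N\|_r$ for $r=1,\infty$, and $q'-N_2$ is continuous if $N$ is bounded.
\end{lemma}

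\begin{proof}
Let $\Phi\ge1$ be the regular homogeneous solution, given by $\Phi(0)=1$ and $\Phi'=\beta^2U^{-2}\int_0^sU^2\Phi$. The condition $q'\in L^1$ forces the flux $U^2(q'-N_2)$ to vanish at $s=0$. Since $\Phi(S)\ne0$, uniqueness follows.

The function $\rho=\Phi'/(\beta\Phi)$ satisfies
\[
(U^2\rho)'=\beta U^2(1-\rho^2),\qquad \rho(0)=0,\qquad 0\le\rho\le1 .
\]
By concavity $U'/U\le1/s$, so $(s^2\rho)'\ge\beta s^2(1-\rho^2)$. Comparison gives $\rho\ge\coth(\beta s)-1/(\beta s)$. Therefore
\[
K(s,t):=\beta\exp\Big(-\beta\Big|\int_s^t\rho\Big|\Big)\lesssim\beta e^{-c\beta|s-t|}
\]
for an absolute $c>0$. With $a=\beta q$ and $z=q'-N_2-\rho a$, equation \eqref{ell} becomes
\[
(U^2z)'=-\beta\rho U^2z+\beta U^2(N_1-\rho N_2),\qquad a'=\beta\rho a+\beta(z+N_2).
\]
Its solution is
\[
z(s)=\int_0^s\frac{U(t)^2}{U(s)^2}K(s,t)(N_1-\rho N_2)\,dt,\qquad a(s)=-\int_s^SK(s,t)(z+N_2)\,dt .
\]
Since $U$ is increasing, Young's inequality gives the bounds.
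\end{proof}

We also need the homogeneous solution $\Gamma$ with $\Gamma(S)=0$ and $\Gamma'(S)=-1$. It is positive and decreasing, and $(\Gamma'^2-\beta^2\Gamma^2)'=-4(U'/U)\Gamma'^2\le0$. Hence $\beta\Gamma\le-\Gamma'$, and
\begin{equation}\label{Gamma}
\int_{s_0}^S\big(|\Gamma'|+\beta\Gamma\big)\le2\Gamma(s_0)\qquad\text{for }0<s_0<S.
\end{equation}

Finally, let $\xi$ be the continuous function that equals $0$ on $[0,1/\mu]$, equals $1$ on $[2/\mu,S]$, and is linear in between. Splitting the integral at $s=\theta^{-1}$ and using \eqref{short}, we get
\begin{equation}\label{tail}
\|\xi U^{-j}g\|_1\lesssim\mu^{j-1/2}\|g\|_w,\qquad j=1,2.
\end{equation}

\subsection{Linear estimates}

\begin{proposition}\label{prop:linear}
If $L$ and $H/L$ are small, then for $N\in\bP$ and $G\in\bG$ the problem \eqref{linear} has a unique solution with $\nabla q\in\bP$ and $\zeta\in\bZ$. It satisfies
\[
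\|\nabla q\|_\bP+\|\zeta\|_\bZ\lesssim\|N\|_\bP+\|G\|_\bG+\|F\|_{H^3}.
\]
\end{proposition}

We first study, at a fixed frequency, the model system
\begin{align}
-\big(U^2(q'-N_2)\big)'+\beta^2U^2q+\beta U^2N_1&=U\zeta,& q(S)&=0,\label{mE}\\
\kappa U\zeta-(\zeta'+G_2)'+\beta^2\zeta&=\beta G_1,&\zeta(S)&=0,\label{mT}
\end{align}
with $q'$ continuous and $\zeta\in H^1$. Denote the wall flux by
\[
\Pi:=-(\zeta'+G_2)(0).
\]
Since $\Re\kappa\ge0$, the Lax--Milgram theorem gives a unique solution of \eqref{mT} for each value of $\Pi$.

\subsubsection{Dissipation term}

Multiplying \eqref{mT} by $w\bar\zeta$ gives
\[
\kappa\|\sqrt U\zeta\|_w^2+\|\zeta'\|_w^2+\beta^2\|\zeta\|_w^2
=\Pi\,\overline{\zeta(0)}-\int w'(\zeta'+G_2)\bar\zeta+\int w\big(\beta G_1\bar\zeta-G_2\bar\zeta'\big).
\]
The left side has modulus at least $\cD(\zeta)^2/\sqrt2$. We have $|w'|\le2\theta w$, while Lemma \ref{lem:hardy} and \eqref{short} give $\theta\|\zeta\|_w\lesssim L^{1/3}\cD(\zeta)$. So, for small $L$,
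\begin{equation}\label{energy}
\cD(\zeta)^2\lesssim|\Pi||\zeta(0)|+\|G\|_w^2 .
\end{equation}

\subsubsection{Rayleigh term}

\begin{lemma}\label{lem:rayleigh}
Let $\zeta$ solve \eqref{mT}. Then \eqref{mE} with $N=0$ has a unique solution, and
\[
|\nabla q|_k\lesssim\mu^{-1/2}\big(\cD(\zeta)+\|G\|_w\big)+\mu|q(0)| .
\]
If $\Pi=0$, the last term can be omitted.
\end{lemma}

\begin{proof}
Write $\cD=\cD(\zeta)$, $J=\int_0^sU\zeta$ and $n=U^{-2}J$, so that $|n|\le U^{-1}\int_0^s|\zeta|$. For $s\le\theta^{-1}$ this is $O(\|\zeta\|_\infty)$. For larger $s$ it is $O(\theta^{1/2}\|\zeta\|_w)$. Lemma \ref{lem:hardy} and \eqref{short} give
\[
\|n\|_\infty\lesssim\mu^{-1/2}\cD .
\]
Equation \eqref{mE} is \eqref{ell} with the source $(0,-n)$. Hence $q$ exists, and
\begin{equation}\label{Linf}
\|\nabla q\|_\infty\lesssim\mu^{-1/2}\cD .
\end{equation}
For the $L^1$ bound we write $U\zeta=J'$ in a different way, using a source $\tilde N$ in \eqref{ell}.

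\emph{Case 1: $\beta\ge|\kappa|^{1/3}$.} Then $\mu\le2\beta$. Take
\[
U^2\tilde N_2=-(1-\xi)J,\qquad \beta U^2\tilde N_1=-(\xi J)'=-\xi'J-\xi U\zeta .
\]
By \eqref{tail}, $\|\tilde N\|_1\lesssim\mu^{-1}\|n\|_\infty+\mu^{-1/2}\|\zeta\|_w\lesssim\mu^{-3/2}\cD$. Lemma \ref{lem:elliptic} completes this case.

\emph{Case 2: $\beta\le|\kappa|^{1/3}$.} Then $\mu^3\le8|\kappa|$. Integrating \eqref{mT} gives
\[
\kappa J=\Pi+\zeta'+G_2+\beta I,\qquad I:=\int_0^s(G_1-\beta\zeta).
\]
Take
\[
U^2\tilde N_2=-(1-\xi)J-\kappa^{-1}\xi(\zeta'+G_2),\qquad U^2\tilde N_1=-\kappa^{-1}(\xi I)' .
\]
Then
\[
U\zeta=-(U^2\tilde N_2)'-\beta U^2\tilde N_1+\kappa^{-1}\Pi\xi' .
\]
On the support of $\xi'$ we have $|I|\lesssim\mu^{-1/2}(\cD+\|G\|_w)$. Together with \eqref{tail} this yields
\[
\|\tilde N\|_1\lesssim\mu^{-3/2}(\cD+\|G\|_w).
\]
Let $q_1$ solve \eqref{ell} with this source, so that $\|\nabla q_1\|_1$ obeys the same bound. If $\Pi=0$, then $q=q_1$ by uniqueness.

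In general, $q-q_1$ is a multiple of $\Gamma$ on $[2/\mu,S]$. By \eqref{Gamma}, the $L^1$ norm of $\nabla(q-q_1)$ on that interval is at most
\[
2|(q-q_1)(2/\mu)|\le2|q(0)|+4\mu^{-1}\|q'\|_\infty+2\|q_1'\|_1 .
\]
On $[0,2/\mu]$ we use \eqref{Linf}.
\end{proof}

\subsubsection{Wall term}

The next lemma takes the place of the slip condition in \cite{GY}.

\begin{lemma}\label{lem:wall}
Let $(q,\zeta)$ solve \eqref{mE}--\eqref{mT} with $N=G=0$ and $\Pi\neq0$. Then $q(0)\ne0$, and $\cD(\zeta)\lesssim\mu^{3/2}|q(0)|$.
\end{lemma}

\begin{proof}
Both functions are smooth on $[0,S]$, and
\[
\zeta=-U(q''-\beta^2q)-2U'q',\qquad \zeta(0)=-2\gamma q'(0).
\]
Multiply \eqref{mT} by $\bar q$ and integrate by parts twice. This gives
\[
\Pi\,\overline{q(0)}=\kappa\int U^2\big(|q'|^2+\beta^2|q|^2\big)+2\gamma|q'(0)|^2+\int U|q''-\beta^2q|^2+2\int U'q'(\bar q''-\beta^2\bar q).
\]
We take real parts and use the two identities
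\begin{align*}
\int U|q''-\beta^2q|^2&=\int U\big(|q''|^2+2\beta^2|q'|^2+\beta^4|q|^2\big)+2\beta^2\Re\int U'q'\bar q,\\
2\Re\int U'q'\bar q''&=U'(S)|q'(S)|^2-\gamma|q'(0)|^2-\int U''|q'|^2 .
\end{align*}
The terms containing $\int U'q'\bar q$ cancel. Since $\Re\kappa\ge0$, $U'\ge0$ and $U''\le0$, we obtain
\begin{equation}\label{wall}
|\Pi||q(0)|\ge\gamma|q'(0)|^2=\frac{|\zeta(0)|^2}{4\gamma}.
\end{equation}

Testing \eqref{mT} with $1-\xi$ gives
\[
\Pi=\int(\kappa U+\beta^2)(1-\xi)\zeta-\int\xi'\zeta' ,
\]
so $|\Pi|\lesssim\mu^{1/2}\cD(\zeta)$ by Lemma \ref{lem:hardy}. Combined with \eqref{energy}, this shows that
\[
\cD(\zeta)\lesssim\mu^{1/2}|\zeta(0)|,\qquad |\Pi|\lesssim\mu|\zeta(0)| .
\]
In particular $\zeta(0)\ne0$. Now \eqref{wall} gives $|\zeta(0)|\lesssim\mu|q(0)|$, and the lemma follows.
\end{proof}

\subsubsection{Proof of Proposition \ref{prop:linear}}

First solve the model system with $\Pi=0$. By \eqref{energy} and Lemmas \ref{lem:elliptic} and \ref{lem:rayleigh},
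\[
|\nabla q|_k+\mu^{-1/2}\cD(\zeta)\lesssim|N|_k+\mu^{-1/2}\|G\|_w ,\qquad \mu|q(0)|\le|\nabla q|_k .
\]
By Lemma \ref{lem:wall}, exactly one homogeneous solution can be added so that $q(0)=\hat F(k)$. Lemmas \ref{lem:rayleigh} and \ref{lem:wall} bound this correction, and the sum satisfies
\begin{equation}\label{perfreq}
|\nabla q|_k+\mu^{-1/2}\cD(\zeta)\lesssim|N|_k+\mu^{-1/2}\|G\|_w+\mu|\hat F(k)| .
\end{equation}

Put $\alpha=\theta^2\kappa$, so that $|\alpha|=\beta$ and $|\alpha^2+\beta^2|=2\beta\theta^2\lambda$. The transform of \eqref{linear} is the model system with $N_1$ and $G_1$ replaced by
\[
\beta^{-1}\big(\alpha N_1-(\alpha^2+\beta^2)q\big)\qquad\text{and}\qquad\beta^{-1}\big(\alpha G_1+(\alpha^2+\beta^2)\zeta\big).
\]
We have $\|q\|_r\le S\|q'\|_r$ and $\theta^2\lambda S=2H/L$. Also $\theta^2\lambda\|\zeta\|_w\lesssim\theta^2\cD(\zeta)$. The extra terms are therefore small perturbations in \eqref{perfreq}, and a Neumann series solves the transformed problem with the same bound.

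Multiply by $\langle k\rangle^2$ and take the $L^2$ norm in $k$. Since $\mu\lesssim\langle k\rangle$ and $\|WF\|_{H^3}\le2\|F\|_{H^3}$ for small $\theta$, the proposition follows. \qed

\subsection{Nonlinear estimates}

Fix $\chi_0\in C_c^\infty(-2,2)$ with $\chi_0=1$ on $[-1,1]$, and put $\chi=\chi_0(\lambda X)$. Let $\|a\|_\bM$ be the larger of the norms of multiplication by $a$ on $\bP$ and on $\bG$.

\begin{lemma}\label{lem:mult}
\begin{enumerate}
\item[(a)] Let $a=a_0(\lambda X,s)$ be smooth and vanish for $|\lambda X|\ge2$. If $|\partial_1^ja_0|\le c$ for $j\le6$, then $\|a\|_\bM\lesssim c$. If $|\partial_1^ja_0|\le\theta w^{-1/2}$ for $j\le6$, then $\|ag\|_\bG\lesssim L^{1/3}\|g\|_\bP$.
\item[(b)] $\|\chi p\|_\bM\lesssim\|p\|_\bP$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The ordinary Fourier transform of $a$ is $O(c\lambda^{-1}\langle k/\lambda\rangle^{-6})$. The ratios $\mu(k)/\mu(k')$ and $\langle k\rangle/\langle k'\rangle$ are $O(\langle(k-k')/\lambda\rangle)$. Young's inequality gives the first claim. For the second, use in addition
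\[
\theta\mu^{-1/2}\|\hat g\|_2\le\theta\mu^{-1}|\hat g|_k\le L^{1/3}|\hat g|_k .
\]

(b) We have $W\chi pg=(\chi/W)(Wp)(Wg)$, and (a) applies to $\chi/W$. So it suffices to bound the convolution $\hat p*\hat g$. By the Cauchy--Schwarz inequality,
\[
\int\|\hat p\|_\infty\,dk\lesssim\|p\|_\bP,\qquad \int\|\hat g\|_w\,dk+\Big(\int\|\hat g\|_w^2\,dk\Big)^{1/2}\lesssim\|g\|_\bG .
\]
In the convolution, one factor has frequency $k_1$ with $|k_1|\ge|k|/2$.

For $g\in\bP$, the weights $\langle k\rangle^2$ and $\mu(k)$ are bounded by constant multiples of their values at $k_1$. We put the other factor in $L^1_kL^\infty_s$.

For $g\in\bG$ and $|k|\ge1$, the same argument works, because
\[
\langle k\rangle^2\mu(k)^{-1/2}\lesssim\langle k_1\rangle^2\mu(k_1)^{-1/2}\lesssim\langle k_1\rangle^2 .
\]
Here $\hat p$ is measured in $L^\infty_s$ and $\hat g$ in $\|\cdot\|_w$. For $|k|\le1$, the Cauchy--Schwarz inequality gives $\|\hat p*\hat g\|_w\lesssim\|p\|_\bP\|g\|_\bG$, and $\int_{-1}^1\mu^{-1}dk\le3$.
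\end{proof}

\subsubsection{Proof of Theorem \ref{Thm_exist}}

We replace \eqref{NG} by
\begin{align*}
N&=\int_0^1\big(DE(\chi p^0+t\chi p)+I\big)p\,dt+\chi N^0,\\
G&=\big(M(\chi p^0+\chi p)-I\big)\nabla\zeta+\int_0^1\big(DM(\chi p^0+t\chi p)p\big)\chi\nabla\omega^0\,dt+\chi G^0 .
\end{align*}
These agree with \eqref{NG} for $|x|\le L$. Proposition \ref{prop:approx} and Lemma \ref{lem:mult} give $\|\chi p^0\|_\bM\lesssim L$.

The transforms of $\chi N^0$ and $\chi G^0$ are bounded by $C\lambda^{-1}\langle k/\lambda\rangle^{-6}$ times the profiles in Proposition \ref{prop:approx}. Also $\theta\le\mu\lesssim_L\theta\langle k/\lambda\rangle$. Hence
\[
\|\chi N^0\|_\bP+\|\chi G^0\|_\bG\lesssim_L\theta^4\lambda^{-1/2}\lesssim_L\theta^{5/2}.
\]

Expand $DE$, $M$ and $DM$ in power series in the multiplier algebra. By Lemma \ref{lem:mult}, the map $(p,\zeta)\mapsto(N,G)$ has Lipschitz constant $O(L^{1/3}+r)$ on the ball of small radius $r$ in $\bP\times\bZ$. Fix $L$ and $H/L$ small, and then $h_0$ small. Proposition \ref{prop:linear} and the contraction principle give a real solution with
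\begin{equation}\label{ball}
\|\nabla q\|_\bP+\|\zeta\|_\bZ+\|N\|_\bP+\|G\|_\bG\lesssim h:=\|F\|_{H^3}+\theta^2 .
\end{equation}

Each of the functions $1$, $|\kappa|$, $\mu^{-1}$, $|\kappa|/\mu$, $\mu^{1/2}$ and $(\mu/|\kappa|)^{1/2}$, multiplied by $\langle k\rangle^{-2}$, is bounded in $L^2(dk)$. Fourier inversion therefore gives, for each $|x|\le L$,
\begin{equation}\label{pointwise}
\begin{aligned}
\sum_{j=0,1}\ \sum_{r=1,\infty}\big(\|\partial_X^jp\|_r+\|\partial_X^jN\|_r\big)&\lesssim h,\\
\|\zeta\|_\infty+\|\zeta_X\|_\infty+\|\nabla\zeta\|_w+\|\sqrt U\zeta\|_w+\|G\|_w&\lesssim h .
\end{aligned}
\end{equation}
In particular $q$ and $q_X$ are bounded, and $|p_1|\lesssim\theta^2$.

Put $\cE:=N-p=E(p^0+p)-E(p^0)+N^0$. Integrating the first equation of \eqref{linear} from $s=0$ gives
\begin{equation}\label{E2}
\Big|\cE_2-U^{-2}\int_0^sU\zeta\Big|\le\theta^2\|\partial_X\cE_1\|_1\lesssim\theta^2 .
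\end{equation}
By the Cauchy--Schwarz inequality, $|\int_0^sU\zeta|\lesssim U(s)\|\sqrt U\zeta\|_w$. Since $\partial E_2/\partial\mathsf p_2$ is close to $-1$, we conclude that
\begin{equation}\label{decay}
|p|\lesssim1/U,\qquad |\cE_1|\lesssim\theta^2 .
\end{equation}

As $\mathsf p=p^0+p$ is small, the map $(X,s)\mapsto(\theta^3X,\theta^5(s+\mathsf q))$ is a $C^1$ diffeomorphism for $|x|<L$. Its image contains $\Omega_\varepsilon$. For $s>0$ the system \eqref{system} is elliptic, with $\mathsf q\in C^1$ and $\omega$ H\"older continuous. Interior regularity makes both smooth, so \eqref{scaled} holds.

The stream function is $C^1$ up to the wall and has a bounded Laplacian, and it vanishes on the wall together with its gradient. Thus the velocity is locally $H^1$ up to the wall and solves \eqref{NS}--\eqref{noslip}. It is smooth there by standard boundary regularity \cite{Galdi}.

Finally, by \eqref{velocity} and \eqref{decay}, $u^\varepsilon$ differs from $\theta U/(1+p_2^0)$ by $O(\theta)$, and $|v^\varepsilon|\lesssim\theta^2$. A vertical shift by $\theta^5q$ changes $u_B$ by $O(\theta)$. The last estimate of Proposition \ref{prop:approx} now gives \eqref{close}. \qed

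\section{The triple-deck limit}\label{sec:limit}

\subsection{The limit system}

For $\theta=0$ we define $\bP_0$, $\bG_0$ and $\bZ_0$ as above, with
\[
\lambda=\beta=0,\qquad \mu=|k|^{1/3},\qquad w=1,\qquad U=\gamma s,\qquad S=\infty .
\]
Lemma \ref{lem:hardy}, the bounds \eqref{tail}, \eqref{energy} and \eqref{pointwise}, and Lemma \ref{lem:mult}(b) with $\chi=1$ hold with the same proofs.

We describe solutions of \eqref{TD} by their streamlines $Y=s+q(X,s)$, on which
\[
u=\frac{\gamma s}{1+q_s},\qquad v=q_Xu,\qquad \zeta:=u_Y-\gamma .
\]
The class in Theorem \ref{Thm_limit} is
\begin{equation}\label{class}
\|q_s\|_{\bP_0}+\|\zeta\|_{\bZ_0}\le r_0,
\end{equation}
where $r_0$ is a small absolute constant. Put $e(t):=\frac12(1+t)^{-2}-\frac12$. In this class, \eqref{TD} is equivalent to
\begin{gather}
\gamma s^2e(q_s)=\int_0^st\zeta\,dt,\qquad q(X,0)=F(X),\label{L1}\\
\gamma^2s^2\partial_Xe(q_s)-\frac{\zeta_s}{1+q_s}=-|\partial_X|A',\qquad A:=-q(X,\infty).\label{L2}
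\end{gather}
Indeed, $u^2/2=\gamma^2s^2(e(q_s)+\frac12)$. So \eqref{L1} says that $u_Y=\gamma+\zeta$, and \eqref{L2} is the momentum equation along streamlines. Since $\sqrt s\,\zeta(X,\cdot)\in L^2$, \eqref{L1} gives $sq_s\to0$ as $s\to\infty$. Hence $u-\gamma Y\to\gamma A$. Lastly $\hat A\in L^1$, so $A(\pm\infty)=0$. We also note that $A'\in H^1(\bR)$.

\subsection{The lower deck}

Let $\theta\to0$ along any sequence. On compact sets of $X$, Proposition \ref{prop:approx} gives $|p^0|\lesssim\theta^3$ and $q^0_X\to0$, uniformly in $s$. It also gives $\omega^0\to\gamma$ for bounded $s$, and $q^0\to0$ for $s\lesssim\theta^{-2}$.

By \eqref{ball}, $q_{XX}$ is bounded in $L^2_{\rm loc}(dX)$, uniformly in $s$. Together with \eqref{pointwise}, this shows that $q$, $q_X$ and $\zeta$ are bounded and equicontinuous. Along a subsequence they converge locally uniformly on $\bR\times[0,\infty)$ to $q^*$, $q^*_X$ and $\zeta^*$. Moreover, $\zeta_s$ converges weakly in $L^2_{\rm loc}$.

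Since $\cE_2=e(q_s)+o(1)$ locally, \eqref{E2} shows that $q_s$ converges locally uniformly as well, and that $(q^*,\zeta^*)$ satisfies \eqref{L1}. The norms in \eqref{class} are convex, and they are lower semicontinuous by Fatou's lemma. So \eqref{ball} passes to the weak limit, and \eqref{class} holds once $h_0$ is small.

Define the flux
\[
\Pi:=U^2\partial_X\cE_2-\zeta_s-G_2 .
\]
Eliminating $U\zeta_X$ between the two equations of \eqref{linear} gives
\begin{equation}\label{flux}
\nabla\cdot\big(U^2\partial_X\cE-\nabla\zeta-G\big)=0 .
\end{equation}
Fix $\varphi\in C_c^\infty(\bR)$ and write $[g]:=\int g\varphi\,dX$. Test \eqref{flux} with $\varphi$ and move the $X$-derivatives onto $\varphi$. Using $|\cE_1|\lesssim\theta^2$, $U\le\theta^{-1}$ and $\|G\|_1\lesssim\theta^{-1/2}$, we get
\begin{equation}\label{const}
\big|[\Pi](s)-[\Pi](0)\big|\lesssim\theta^2s+\theta^{3/2}.
\end{equation}
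By the convergences above, $\Pi$ tends weakly in $L^2_{\rm loc}$ to
\[
\Pi^*:=\gamma^2s^2\partial_Xe(q^*_s)-\frac{\zeta^*_s}{1+q^*_s}.
\]
By \eqref{const}, $\Pi^*$ does not depend on $s$, and $[\Pi](0)\to[\Pi^*]$. Put $A:=-q^*(\cdot,\infty)$. It remains to prove that $\Pi^*=-|\partial_X|A'$.

\subsection{The main and upper decks}

The definition of $\Pi$ can be written as
\[
\partial_sq_X=\partial_XN_2-U^{-2}(\Pi+\zeta_s+G_2).
\]
Let $1\le R\le\theta^{-1}$. On compact sets of $X$, \eqref{pointwise} and \eqref{decay} give
\begin{equation}\label{Ntail}
\int_R^S|N|\,ds\lesssim\|p\|_1\sup_{s\ge R}\big(|p|+|p^0|\big)+\|N^0\|_1\lesssim\frac1R .
\end{equation}
As in \eqref{tail}, we have $\int_R^SU^{-2}|\zeta_s+G_2|\lesssim R^{-3/2}$. Also $U^{-2}=\theta^2+O(s^{-2})$. With \eqref{const} we obtain, for $R\le s_1\le s_2\lesssim\theta^{-2}$,
\begin{equation}\label{match}
[q_X](s_2)-[q_X](s_1)=-\theta^2(s_2-s_1)\big([\Pi](0)+O(\theta^2s_2)\big)+O(1/R).
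\end{equation}

\subsubsection{Main deck}
Take $s_1=R$ and $s_2=\sigma/\theta$ in \eqref{match}. Let $\theta\to0$, and then $R\to\infty$. Since $q_X$ is equicontinuous in $X$, we find
\begin{equation}\label{maindeck}
q_X(X,\sigma/\theta)\to-A'(X)\qquad\text{locally uniformly in }\{\sigma>0\}.
\end{equation}

\subsubsection{Upper deck}
Put $g^\theta(X,Z):=q_X(X,Z/\theta^2)$. These functions are bounded and equicontinuous in $X$. By \eqref{match} with $R=\theta^{-1}$, they are also equicontinuous in $Z>0$ up to an error $o(1)$. So a subsequence converges locally uniformly in $\{Z>0\}$ to a bounded function $g$.

In these variables, with $f'=f'(Z/\theta)$, equation \eqref{flux} reads
\[
\operatorname{div}_{X,Z}\big(f'^2\nabla_{X,Z}g^\theta\big)=\operatorname{div}_{X,Z}\big(\theta^{-2}f'^2\partial_XN-\nabla\zeta-G\big).
\]
On compact subsets of $\{Z>0\}$ we have $f'\to1$ smoothly. There $\theta^{-2}N\to0$ in $L^1(dX\,dZ)$ by \eqref{Ntail}, and $\nabla\zeta+G\to0$ in $L^1(dX\,dZ)$ by \eqref{pointwise}. Hence $g$ is harmonic.

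Now take $s_1=R$ and $s_2=Z/\theta^2$ in \eqref{match}. Let $\theta\to0$, and then $R\to\infty$. This gives
\[
[g](Z)=-[A']-Z[\Pi^*]+O(Z^2).
\]
A bounded harmonic function in the half-plane is the Poisson integral of its boundary values. Therefore
\begin{equation}\label{upperdeck}
g=-e^{-Z|\partial_X|}A'.
\end{equation}
Comparing the terms of order $Z$ gives $\Pi^*=-|\partial_X|A'$. Thus $(q^*,\zeta^*)$ solves \eqref{L1}--\eqref{L2}.

\subsection{Uniqueness for the limit system}

Let $(q,\zeta)$ be the difference of two solutions in the class \eqref{class}. Let $N$ and $G$ be the corresponding differences of $e(q_s)+q_s$ and of $-q_s\zeta_s/(1+q_s)$. By Lemma \ref{lem:mult}(b),
\begin{equation}\label{diff}
\|N\|_{\bP_0}+\|G\|_{\bG_0}\lesssim r_0\big(\|q_s\|_{\bP_0}+\|\zeta\|_{\bZ_0}\big).
\end{equation}
For a function $\zeta$ of $s$, put $n[\zeta]:=(\gamma s^2)^{-1}\int_0^st\zeta\,dt$. For almost every $k$, the Fourier transforms satisfy
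\[
q'=N-n[\zeta],\qquad q(0)=0,\qquad ik\gamma s\zeta=(\zeta'+G)',\qquad -(\zeta'+G)(0)=ik|k|\,q(\infty).
\]

Let $\zeta_1$ solve the third equation with $(\zeta_1'+G)(0)=0$. Then $\cD(\zeta_1)\lesssim\|G\|_2$, and $n[\zeta_1]=(\zeta_1'+G)/(ik\gamma^2s^2)$. We use this formula and \eqref{tail} for $s\ge1/\mu$, and the bound $|n[\zeta_1]|\lesssim\|\zeta_1\|_\infty$ for all $s$. The result is
\[
|n[\zeta_1]|_k\lesssim\mu^{-1/2}\|G\|_2 .
\]

The function $\zeta-\zeta_1$ is a square integrable solution of Airy's equation. So it equals $c\,\Ai(\tau s)$, where $\tau=(i\gamma k)^{1/3}$ is the principal root. We have
\[
\int_0^\infty n[\Ai(\tau\,\cdot)]\,ds=\frac1\gamma\int_0^\infty\Ai(\tau s)\,ds=\frac1{3\gamma\tau}.
\]
The boundary conditions therefore give
\[
c\,\Big(\frac1{3\gamma\tau}+\frac{\tau|\Ai'(0)|}{ik|k|}\Big)=\int_0^\infty\big(N-n[\zeta_1]\big)\,ds .
\]
For $\pm k>0$, the two terms in the bracket have arguments $\mp\pi/6$ and $\mp\pi/3$. Their sum has modulus $\gtrsim\mu^{-1}$, and hence $|c|\lesssim|N|_k+\mu^{-1/2}\|G\|_2$.

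By scaling, $\mu^{-1/2}\cD(\Ai(\tau\,\cdot))+|n[\Ai(\tau\,\cdot)]|_k\lesssim1$. Altogether,
\[
\|q_s\|_{\bP_0}+\|\zeta\|_{\bZ_0}\lesssim\|N\|_{\bP_0}+\|G\|_{\bG_0}.
\]
For small $r_0$, this and \eqref{diff} show that the two solutions coincide.

\subsection{Proof of Theorem \ref{Thm_limit}}

We have shown that \eqref{TD} has exactly one solution in the class \eqref{class}. The limits above therefore do not depend on the subsequence.

By \eqref{velocity}, $v^\varepsilon=\theta^2(q^0_X+q_X)u^\varepsilon$. The maps $s\mapsto s+\mathsf q$ and their inverses converge locally uniformly. So the convergence of $q$, $q_X$, $q_s$ and $\zeta$ gives the three limits in (i). In the scaled variables,
\[
\theta P^\varepsilon_x=-(\Psi_Y^2)_X+(\Psi_X\Psi_Y)_Y+\Psi_{YYY}+\theta^4\Psi_{XXY},
\]
and the right side tends to $P'$ in distributions.

In the main deck $\eta=\theta s+O(\theta)$, and in the upper deck $Z=\theta^2s+O(\theta^2)$. Hence (ii) and (iii) follow from \eqref{close}, \eqref{maindeck} and \eqref{upperdeck}.

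Finally, suppose that $\zeta^*(\cdot,0)\equiv0$. Then \eqref{energy} at $\theta=0$ and Lemma \ref{lem:mult}(b) give $\|\zeta^*\|_{\bZ_0}\lesssim r_0\|\zeta^*\|_{\bZ_0}$, so $\zeta^*=0$. By \eqref{L1} and \eqref{L2}, $q^*_s=0$ and $|\partial_X|A'=0$. Therefore $F=-A=0$. \qed

\section{Construction of the approximate solution}\label{sec:approx}

We now prove Proposition \ref{prop:approx}. In this section $x=\theta^3X$, $\sigma=\theta s$ and $y=\theta^5s$. Every $O(\cdot)$ bound also holds after applying $\partial_x^j$ with $j\le6$.

\subsection{The Prandtl profile}

For $|x|\le\frac12$, define $Q(x,\sigma)$ and $\varpi(x,\sigma)$ by
\[
\sqrt{1+x}\,f\Big(\frac{\sigma+Q}{\sqrt{1+x}}\Big)=f(\sigma),\qquad \varpi:=\frac1{\sqrt{1+x}}\,f''\Big(\frac{\sigma+Q}{\sqrt{1+x}}\Big).
\]
Since $\sqrt f$ is a smooth diffeomorphism of $[0,\infty)$, the function $Q$ is smooth, and $1+Q_\sigma$ is bounded below by a positive constant. Also $Q(0,\sigma)=Q(x,0)=0$. The functions $\varpi$ and $Q-b(\sqrt{1+x}-1)$ decay rapidly in $\sigma$, together with all their derivatives.

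On the Blasius streamline $\eta=\sigma+Q$, the velocity is $f'(\sigma)/(1+Q_\sigma)$ and the vorticity is $\varpi$. The definition of vorticity, and the Prandtl equation differentiated in $\eta$, give
\begin{equation}\label{blasius}
f'\varpi=\partial_\sigma\frac{f'^2}{2(1+Q_\sigma)^2},\qquad f'\varpi_x=\partial_\sigma\frac{\varpi_\sigma}{1+Q_\sigma}.
\end{equation}

\subsection{The Euler correction}

The displacement effect of the Blasius layer is described by
\[
B(x,y):=b\,\Re\big(\sqrt{1+x+iy}-1\big).
\]
This function is harmonic and even in $y$, and $B(x,0)=Q(x,\infty)$. We set
\[
q^0:=\theta^{-1}\big(Q(x,\sigma)-B(x,0)+B(x,y)\big),\qquad \omega^0:=\varpi(x,\sigma).
\]
Then
\begin{equation}\label{p0}
p^0=(0,Q_\sigma)+\theta^4(B_x,B_y)+O\big(\theta^4(1+\sigma)^{-2}\big),\qquad \nabla\omega^0=(\theta^5\varpi_x,\theta\varpi_\sigma).
\end{equation}
This gives the stated bounds on $q^0$, $p^0$ and $\omega^0$. The comparison with $u_B$ follows from $|B(x,y)-B(x,0)|\lesssim\theta^4\sigma$ and the rapid decay of $f''$.

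\subsection{The remainders}

By \eqref{blasius}, $U\omega^0=\nabla\cdot\big(U^2E(0,Q_\sigma)\big)$. Since $DE(0)=-I$ and $Q_\sigma$ decays rapidly, \eqref{p0} gives
\[
E(p^0)-E(0,Q_\sigma)=-\theta^4(B_x,B_y)+N^1,\qquad N^1=O\big(\theta^4(1+\sigma)^{-2}+\theta^8\big).
\]
Because $B$ is harmonic,
\[
\nabla\cdot\big(U^2\theta^4(B_x,B_y)\big)=2\theta^4UU'B_y=\partial_s(U^2m),\qquad m:=\frac{\theta^4}{f'(\sigma)^2}\int_0^\sigma2f'f''B_y\,d\sigma' .
\]
Because $B$ is even in $y$, we have $B_y=O(\theta^4\sigma)$, and so $m=O(\theta^8)$. We take $N^0:=N^1-(0,m)$.

By \eqref{blasius} again, $U\omega^0_X=\partial_s\big(\omega^0_s/(1+Q_\sigma)\big)$. We take
\[
G^0:=M(p^0)\nabla\omega^0-\Big(0,\frac{\omega^0_s}{1+Q_\sigma}\Big),
\]
which is $O\big(\theta^5(1+\sigma)^{-2}\big)$ by \eqref{p0}. This proves Proposition \ref{prop:approx}. \qed

\end{document}
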